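\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}
\usepackage[margin=30truemm]{geometry}

\title[MMP for families with K\"ahler central fiber]{Minimal model program for semistable families with K\"ahler central fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{step1}{Step}
\newtheorem{step2}{Step}
\newtheorem{step3}{Step}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\BC}{H^{1,1}_{\rm BC}}
\newcommand{\Supp}{{\rm Supp}\,}

\begin{document}

\begin{abstract}
We construct the minimal model program with scaling for proper dlt families of complex analytic spaces with K\"ahler central fiber, in every dimension, and we prove that it terminates. The total space need not be projective over the base, or even K\"ahler. For klt pairs with K\"ahler total space, the resulting minimal models are good. In particular, after a finite base change, every one-parameter K\"ahler degeneration is bimeromorphic to a good minimal model or to a Fano fibration.
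\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Nakayama \cite{nakayama} began the minimal model theory of morphisms of complex analytic spaces with a view to degenerations. For projective morphisms, Fujino \cite{fujino-bchm} established the minimal model program (MMP) for Kawamata log terminal (klt) pairs, and Enokizono and Hashizume \cite{eh} extended it to log canonical (lc) pairs. Degenerations of non-algebraic tori, K3 surfaces and other compact K\"ahler manifolds lie outside this theory. For semistable K\"ahler families of threefolds, the MMP is due to Das, Hacon and P\u{a}un \cite{dhp}. In higher dimensions, the MMP is now available for {\em compact} K\"ahler pairs, by Hacon and Xie \cite{hx}, Hacon and Wang \cite{hw}, and Hu and Liu \cite{hl}. It has been applied to particular classes of families in \cite{hlr}, \cite{hl-family} and \cite{matsumura}.

This paper establishes the semistable MMP without projectivity in all dimensions. Let $Y\subset \mathbb{C}^{d}$ be a polydisc centered at $0$, with coordinates $t_{1},\dots,t_{d}$, and put $H=\{t_{1}\cdots t_{d}=0\}$. A {\em dlt family} $\pi\colon (X,\Delta)\to Y$ consists of a proper surjective morphism with connected fibers from a normal analytic variety, and an effective $\QQ$-divisor $\Delta$, such that $(X,\Delta+\pi^{*}H)$ is dlt. Semistable degenerations are examples. We write $F=\pi^{-1}(0)$ and replace projectivity by the following condition.
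\begin{itemize}
\item[(K)] Some class in $H^{2}(F,\RR)$ restricts to a K\"ahler class on every irreducible component of $F$.
\end{itemize}
This holds if $X$ is K\"ahler, but it is weaker. For instance, it holds for a twistor family of K3 surfaces.

Our main results are the next two theorems.

\begin{thm}[cf.~{\cite[Theorem 1.2]{dhp}}]\label{thm--main}
Let $\pi\colon (X,\Delta)\to Y$ be a dlt family satisfying (K). After shrinking $Y$ around $0$, there is a finite sequence of steps of a $(K_{X}+\Delta)$-MMP over $Y$
$$(X,\Delta)=(X_{0},\Delta_{0})\dashrightarrow (X_{1},\Delta_{1})\dashrightarrow\cdots\dashrightarrow (X_{m},\Delta_{m})$$
through dlt families satisfying (K), such that one of the following holds.
\begin{enumerate}[(a)]
\item $K_{X_{m}}+\Delta_{m}$ is nef on every component of the central fiber.
\item There is a projective contraction $X_{m}\to Z$ over $Y$ with $\dim Z<\dim X$ such that $-(K_{X_{m}}+\Delta_{m})$ is ample over $Z$.
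\end{enumerate}
If $X$ is K\"ahler, then all $X_{i}$ can be taken K\"ahler.
\end{thm}

As in \cite{song-tian}, a step contracts the whole face on which the scaled class vanishes (Definition \ref{defn--step}). We impose no $\QQ$-factoriality and no condition on relative Picard numbers.

\begin{thm}\label{thm--good}
Let $(X,\Delta)$ be a pair with $X$ K\"ahler and $\lfloor\Delta\rfloor=0$.
\begin{enumerate}[(1)]
\item In case (a) of Theorem \ref{thm--main}, $K_{X_{m}}+\Delta_{m}$ is semi-ample over a neighborhood of $0$.
\item Let $\pi\colon X\to Y$ be a proper morphism to any connected complex manifold. Suppose that $(X,\Delta)$ is a dlt family in suitable coordinates around each point of $Y$, and that $K_{X}+\Delta$ is pseudo-effective on a very general fiber. Then there is a bimeromorphic contraction $X\dashrightarrow X'$ over the whole of $Y$ which, locally on $Y$, is a sequence as in (1).
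\end{enumerate}
\end{thm}

\begin{cor}\label{cor--degeneration}
Let $X\to \mathbb{D}$ be a proper surjective morphism with connected fibers from a K\"ahler manifold to a disc. After shrinking $\mathbb{D}$ and a finite base change, $X$ is bimeromorphic over $\mathbb{D}$ to a terminal K\"ahler variety $X'$ such that $(X',0)\to\mathbb{D}$ is a dlt family and the following holds. If a very general fiber is not uniruled, then $K_{X'}$ is semi-ample over $\mathbb{D}$. Otherwise $X'$ has a contraction as in Theorem \ref{thm--main} (b).
\end{cor}

We also obtain higher-dimensional analogues of the models of Kulikov \cite{kulikov} and Persson--Pinkham \cite{pp}. The algebraic case is due to Fujino \cite{fujino-ss}.

\begin{cor}\label{cor--kulikov}
Let $X\to\mathbb{D}$ be a semistable degeneration of compact connected complex manifolds with torsion canonical bundle, satisfying (K). After shrinking $\mathbb{D}$, there is a bimeromorphic contraction $X\dashrightarrow X'$, biholomorphic over $\mathbb{D}\setminus\{0\}$, such that $X'$ is terminal, $(X',0)\to \mathbb{D}$ is a dlt family, and $K_{X'}\sim_{\QQ}0$.
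\end{cor}

The proofs follow the plan of \cite{dhp}: contractions are first constructed on the components of $F$, and termination is proved on the strata of $F$. We keep the polarization only as a topological class on $F$, so it never has to be of type $(1,1)$ on nearby fibers. Theorem \ref{thm--contraction} shows that such a class defines a contraction of the total space and descends along it. For termination we combine special termination \cite{fujino-sp}, in the form of \cite[Subsection 3.6]{eh}, with a linearity property of asymptotic vanishing orders (Proposition \ref{prop--affine}).

The scope of these results is limited in three ways. We use the flatness of dlt families, so arbitrary K\"ahler morphisms over bases of dimension at least two are not covered. We prove termination with scaling, and not the termination of arbitrary sequences of flips. We do not prove semi-ampleness in general when $\lfloor\Delta\rfloor\neq0$ or $X$ is not K\"ahler. The results on compact pairs that we use come from recent preprints and are stated in Theorem \ref{thm--compact}.

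Section \ref{sec2} fixes notation and lists known results. Section \ref{sec3} constructs the steps of the MMP. Section \ref{sec4} treats asymptotic vanishing orders on compact K\"ahler pairs. Section \ref{sec5} proves termination, abundance, and the statements above.

\section{Preliminaries}\label{sec2}

We use the terminology of \cite{fujino-bchm} and \cite{eh}, except that a {\em contraction} is any proper morphism $\phi\colon X\to Z$ with $\phi_{*}\OO_{X}=\OO_{Z}$. {\em Very general} means outside an analytically meagre subset. Near a compact set we regard $K_{X}+\Delta$ as a $\QQ$-line bundle, and we use the same symbol for its cohomology class. Discrepancies are denoted by $a(E,X,\Delta)$.

\subsection{Dlt families}

Near a compact set, an lc pair is dlt if and only if it is simple normal crossing (snc) at the general points of all its lc centers. Let $(X,\Theta)$ be a dlt pair. We use the following standard facts; see \cite[Section 4.2]{kollar} and, for analytic spaces, \cite{fujino-bchm}, \cite{fujino-cone} and \cite{fujino-qlog}.
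\begin{itemize}
\item[(D1)] $X$ has rational singularities, and hence is Cohen--Macaulay.
\item[(D2)] The lc centers of codimension $k$ are the components of the intersections of $k$ distinct components of $\lfloor\Theta\rfloor$. Each lc center $P$ is normal, and $K_{P}+B=(K_{X}+\Theta)|_{P}$ defines a dlt pair $(P,B)$. Its lc centers are those of $(X,\Theta)$ strictly contained in $P$. If $r\Theta$ is integral, then the coefficients of $B$ have the form $1-\frac{k}{rl}$ with integers $l\geq1$ and $0\leq k\leq r$.
\item[(D3)] Every reduced union of lc centers is seminormal. Hence the scheme-theoretic intersection of two such unions is reduced.
\item[(D4)] If $\psi\colon X\to Z$ is projective and $-(K_{X}+\Theta)$ is $\psi$-ample, then $R^{i}\psi_{*}\mathcal{I}_{D}=0$ for all $i>0$ and every reduced, possibly empty, union $D$ of lc centers.
\end{itemize}

For a dlt family we always put $\Theta=\Delta+\pi^{*}H$. Since $\pi^{*}H$ is principal, $K_{X}+\Theta$ and $K_{X}+\Delta$ are the same $\QQ$-line bundle. A {\em stratum} is an lc center of $(X,\Theta)$ contained in $F$. There are finitely many strata, and they are compact.

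\begin{lem}\label{lem--flat}
For a dlt family, $\pi$ is flat along $F$, the fiber $F$ is reduced, and its components are strata.
\end{lem}

\begin{proof}
The divisors $\{\pi^{*}t_{j}=0\}$ are reduced, lie in $\lfloor\Theta\rfloor$, and have no common components. By (D2), each component of $F$ is an lc center of codimension $d$. At its general point, $t_{1},\dots,t_{d}$ are part of a coordinate system. By (D1) they form a regular sequence along $F$. So $\pi$ is flat there, and $F$ is Cohen--Macaulay and generically reduced.
\end{proof}

\subsection{K\"ahler classes}

For a normal space $X$ we have $\BC(X)=H^{1}(X,\mathcal{H}_{X})$, where $\mathcal{H}_{X}\cong\OO_{X}/\RR$ is the sheaf of pluriharmonic functions. If $P$ is compact K\"ahler with rational singularities, then $\BC(P)\to H^{2}(P,\RR)$ is injective \cite[Section 3]{hp}, and we identify $\BC(P)$ with its image.

A class in $H^{2}(F,\RR)$ is called {\em K\"ahler} (resp.~{\em nef}) {\em on $F$} if it is K\"ahler (resp.~nef) on every component of $F$. We use three facts.
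\begin{itemize}
\item[(C1)] Let $\psi\colon P\to Z$ be a morphism of compact spaces, $\gamma$ a K\"ahler class on $Z$, and $L$ a $\QQ$-line bundle on $P$. If $\psi^{*}\gamma+L$ is K\"ahler, then $L$ is $\psi$-ample. If $L$ is $\psi$-ample, then $\psi^{*}\gamma+\epsilon L$ is K\"ahler for small $\epsilon>0$.
\item[(C2)] A class in $\BC(X)$ which is K\"ahler on $F$ is K\"ahler on a neighborhood of $F$ (\cite[Proposition 3.3 (i), (ii)]{dp}).
\item[(C3)] In a smooth family of compact K\"ahler manifolds over a connected manifold, a flat $(1,1)$-class which is K\"ahler on the fibers over a non-empty open set is K\"ahler on a very general fiber (\cite[Theorem 0.9]{dp}).
\end{itemize}

\subsection{Compact K\"ahler pairs}

For generalized klt (gklt) pairs $(P,B+\boldsymbol{\beta})$ we follow \cite{hx}. Such a pair arises from a log resolution $\nu\colon U\to P$, a nef class $\beta$ on $U$, and a relation $\nu^{*}\alpha=K_{U}+\Gamma+\beta$. Here $\alpha\in\BC(P)$, the divisor $\Gamma$ is snc with coefficients less than one, and $B=\nu_{*}\Gamma\geq0$. One writes $\alpha=K_{P}+B+\boldsymbol{\beta}_{P}$. If $\beta$ is K\"ahler, then $B+\boldsymbol{\beta}_{P}$ is modified big.

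\begin{thm}\label{thm--compact}
Let $(P,B+\boldsymbol{\beta})$ be a compact K\"ahler gklt pair, and put $\alpha=K_{P}+B+\boldsymbol{\beta}_{P}$.
\begin{enumerate}[(1)]
\item {\rm (\cite[Theorem 1.4]{hx})} If $\alpha$ is nef and $B+\boldsymbol{\beta}_{P}$ is modified big, then $\alpha=\psi^{*}\gamma$ for a contraction $\psi\colon P\to Z$ and a K\"ahler class $\gamma$ on $Z$.
\item {\rm (\cite[Theorems 1.3 and 1.5]{hx})} Every $\alpha$-negative extremal ray is spanned by a curve $C$ with $\alpha\cdot C\geq-2\dim P$. If $P$ is smooth, $B+\boldsymbol{\beta}_{P}$ is big, and $\alpha$ is pseudo-effective, then an $\alpha$-MMP with scaling of a K\"ahler class ends with a good minimal model. Its extremal contractions have Moishezon fibers.
\end{enumerate}
For usual pairs we also have the following.
\begin{enumerate}[(1)]
\setcounter{enumi}{2}
\item {\rm (\cite{hl}; see \cite[Corollary 1.2]{hw} for klt pairs)} A log smooth compact K\"ahler lc pair with rational boundary and pseudo-effective log canonical class has a good minimal model. In particular, a nef log canonical divisor of a compact K\"ahler klt pair with rational boundary is semi-ample.
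\end{enumerate}
\end{thm}

Part (3) depends on the abundance theorems of \cite{oai-proj} and \cite{oai-kahler}; see the discussion before \cite[Corollary 1.2]{hw}.

Let $(P,B)$ be a compact K\"ahler dlt pair. Fix a log resolution $\nu_{0}\colon U_{0}\to P$ which extracts only divisors of discrepancy greater than $-1$, and which carries an effective exceptional divisor $A_{0}$ with $-A_{0}$ relatively ample. A log resolution $U\to P$ is {\em admissible} if $U$ is obtained from $U_{0}$ by blow-ups of smooth centers. Every modification of $P$ is dominated by an admissible resolution.

\begin{lem}\label{lem--perturb}
Let $\kappa$ be a K\"ahler class on $P$, and let $\nu\colon U\to P$ be admissible. Then
$$\nu^{*}(K_{P}+B+\kappa)+R=K_{U}+B_{U}+\beta,$$
where $R\geq0$ is $\nu$-exceptional, $(U,B_{U})$ is log smooth and klt, and $\beta$ is K\"ahler. Moreover, $K_{P}+B+\kappa$ is the class of a gklt pair on $P$ with modified big boundary.
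\end{lem}

\begin{proof}
Write $\nu_{0}^{*}(K_{P}+B)=K_{U_{0}}+\Gamma$, and let $S$ be the strict transform of $\lfloor B\rfloor$. For $0<\epsilon\ll\delta\ll1$, the class $\nu_{0}^{*}\kappa-\delta A_{0}+\epsilon S$ is K\"ahler, and all coefficients of $\Gamma+\delta A_{0}-\epsilon S$ are less than one. Pull these data back crepantly to $U$. Then move a small multiple of an anti-ample exceptional divisor of $U\to U_{0}$ from the class to the boundary. This gives
$$\nu^{*}(K_{P}+B+\kappa)=K_{U}+\Gamma_{U}+\beta,$$
where $\beta$ is K\"ahler, the coefficients of $\Gamma_{U}$ are less than one, and $\nu_{*}\Gamma_{U}=B-\epsilon\lfloor B\rfloor\geq0$. Let $B_{U}$ and $R$ be the positive and negative parts of $\Gamma_{U}$.
\end{proof}

\section{Fundamental results of minimal model program in families}\label{sec3}

\subsection{Contractions}

The gluing and deformation arguments below are modeled on \cite{dhp}; see also \cite{hx}.

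\begin{thm}\label{thm--contraction}
Let $(X,\Delta)\to Y$ be a dlt family, and let $\kappa\in H^{2}(F,\RR)$ be K\"ahler on $F$. Suppose that $\alpha=K_{X}+\Delta+\kappa$ is nef on $F$. After shrinking $Y$, there are a normal variety $Z$, proper over $Y$ with central fiber $Z_{F}$, a contraction $\phi\colon X\to Z$ over $Y$, and a class $\gamma\in H^{2}(Z_{F},\RR)$ with the following properties.
\begin{enumerate}[(i)]
\item $-(K_{X}+\Delta)$ is $\phi$-ample, and $\alpha=\phi^{*}\gamma$.
\item For each component $P$ of $F$, with Stein factorization $P\to Z_{P}\to Z_{F}$, the pullback of $\gamma$ to $Z_{P}$ is K\"ahler.
\item If $\kappa$ comes from $\BC(X)$, then $\gamma$ extends to a class in $\BC(Z)$, and $\alpha=\phi^{*}\gamma$ holds in $\BC(X)$.
\end{enumerate}
\end{thm}

\begin{proof}
There are four steps.

\begin{step1}
We contract the components of $F$.

Let $P$ be a component of $F$, with $(P,B)$ as in (D2). By Lemma \ref{lem--perturb} and Theorem \ref{thm--compact} (1), we have $\alpha|_{P}=\psi_{P}^{*}\gamma_{P}$ for a contraction $\psi_{P}\colon P\to Z_{P}$ and a K\"ahler class $\gamma_{P}$. Thus $\psi_{P}$ contracts exactly the curves $C$ with $\alpha\cdot C=0$. The class $\psi_{P}^{*}\gamma_{P}-(K_{P}+B)=\kappa|_{P}$ is K\"ahler, so $-(K_{P}+B)$ is $\psi_{P}$-ample by (C1). Hence (D4) applies to $\psi_{P}$.
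\end{step1}

\begin{step1}
We glue these contractions.

Let $P_{1},\dots,P_{r}$ be the components of $F$, and put $V_{j}=P_{1}\cup\dots\cup P_{j}$. We construct contractions $\phi_{j}\colon V_{j}\to Z_{j}$ with two properties:
\begin{itemize}
\item $R^{i}\phi_{j*}\OO_{V_{j}}=0$ for $i>0$, and
\item for $k\leq j$, the restriction $\phi_{j}|_{P_{k}}$ is $\psi_{P_{k}}$ followed by a finite morphism.
\end{itemize}
We start with $\phi_{1}=\psi_{P_{1}}$.

Suppose that $\phi_{j-1}$ is given. Put $P=P_{j}$, $\psi=\psi_{P}$ and $D=P\cap V_{j-1}$. By (D2) and (D3), $D$ is a reduced union of lc centers of $(P,B)$. Let $D'=\psi(D)$, with the reduced structure. Since $R^{1}\psi_{*}\mathcal{I}_{D}=0$, we have $\psi_{*}\OO_{D}=\OO_{D'}$. The fibers of $D\to D'$ are therefore connected. They are projective, and all their curves are $\alpha$-trivial, so $\phi_{j-1}$ maps each of them to a point. Consequently $\phi_{j-1}|_{D}$ factors through a morphism $h\colon D'\to Z_{j-1}$. Conversely, every component of a fiber of $\phi_{j-1}|_{D}$ is projective and has only $\alpha$-trivial curves, so $\psi$ contracts it. Hence $h$ is finite.

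The pushout $Z_{j}=Z_{P}\amalg_{D'}Z_{j-1}$ of a closed embedding and a finite morphism exists as a complex space \cite{kaup}. It contains $Z_{j-1}$ as a closed subspace, whose ideal is the direct image of $\mathcal{I}_{D'}$ under the finite morphism $Z_{P}\to Z_{j}$. Since $V_{j}=P\amalg_{D}V_{j-1}$, we obtain $\phi_{j}\colon V_{j}\to Z_{j}$. Apply $R\phi_{j*}$ to
$$0\to\mathcal{I}_{D}\to\OO_{V_{j}}\to\OO_{V_{j-1}}\to0,$$
where $\mathcal{I}_{D}\subset\OO_{P}$. By (D4) and the induction hypothesis, $R\phi_{j*}\OO_{V_{j}}=\OO_{Z_{j}}$.

Since $F$ is reduced, the case $j=r$ gives $\phi_{F}\colon F\to Z_{F}$ with $R\phi_{F*}\OO_{F}=\OO_{Z_{F}}$.
\end{step1}

\begin{step1}
We extend $\phi_{F}$ to $X$.

By \cite[Proposition 11.4]{km92}, a contraction $\phi_{F}$ of compact complex spaces with $R^{1}\phi_{F*}\OO_{F}=0$ extends to every flat deformation of its source, and the target deforms flatly. By Lemma \ref{lem--flat}, after shrinking $Y$ we obtain $\phi\colon X\to Z$, where $Z$ is proper and flat over $Y$ with central fiber $Z_{F}$. Cut by $t_{1},\dots,t_{d}$ one at a time and apply Nakayama's lemma. This shows that $R\phi_{*}\OO_{X}=\OO_{Z}$ near $Z_{F}$. After shrinking $Y$ again, $\phi$ is a contraction and $Z$ is normal. Ampleness on fibers can be checked on irreducible components and is an open condition. So we may also assume that $-(K_{X}+\Delta)$ is $\phi$-ample.
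\end{step1}

\begin{step1}
We descend $\alpha$.

We have $R^{1}\phi_{*}\OO_{X}=R^{2}\phi_{*}\OO_{X}=0$. By the exponential sequence, $R^{1}\phi_{*}\mathbb{Z}=0$ and $R^{1}\phi_{*}\OO_{X}^{*}\to R^{2}\phi_{*}\mathbb{Z}$ is surjective. Let $\Phi$ be a fiber of $\phi_{F}$. Then $\Phi$ is projective, and $\alpha|_{\Phi}$ is the class of an $\RR$-line bundle of degree zero on all curves. Such an $\RR$-line bundle is a real combination of numerically trivial line bundles, and their Chern classes are torsion. Hence $\alpha|_{\Phi}=0$. The exact sequence
$$0\to H^{2}(Z_{F},\RR)\to H^{2}(F,\RR)\to H^{0}(Z_{F},R^{2}\phi_{F*}\RR)$$
gives a unique $\gamma$ with $\alpha=\phi^{*}\gamma$. This proves (i).

Similarly $R^{1}\psi_{P*}\RR=0$, so $\psi_{P}^{*}$ is injective on $H^{2}$. The pullback of $\gamma$ to $Z_{P}$ is therefore $\gamma_{P}$, which proves (ii).

For (iii), the sequence $0\to\RR\to\OO_{X}\to\mathcal{H}_{X}\to0$ gives $\phi_{*}\mathcal{H}_{X}=\mathcal{H}_{Z}$ and an injection $R^{1}\phi_{*}\mathcal{H}_{X}\to R^{2}\phi_{*}\RR$. The section of $R^{2}\phi_{*}\RR$ defined by $\alpha$ has zero germ at every point of $Z_{F}$. So it vanishes after shrinking $Y$, and $\alpha$ comes from $H^{1}(Z,\mathcal{H}_{Z})$.
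\end{step1}
This completes the proof.
\end{proof}

\subsection{Steps of MMP with scaling}

\begin{defn}\label{defn--step}
A {\em step of a $(K_{X}+\Delta)$-MMP over $Y$} is a diagram
$$X\overset{\phi}{\longrightarrow}Z\overset{\phi^{+}}{\longleftarrow}X^{+}$$
of projective bimeromorphic morphisms of normal varieties over $Y$, subject to the following conditions. The morphism $\phi$ is not biholomorphic near $F$, and $\phi^{+}$ is small. Both $-(K_{X}+\Delta)$ and $K_{X^{+}}+\Delta^{+}$ are ample over $Z$, where $\Delta^{+}$ is the strict transform of $\Delta$. We write $\Sigma\subset Z$ for the image of the exceptional locus of $\phi$.
\end{defn}

Let $p\colon W\to X$ and $q\colon W\to X^{+}$ be a common resolution of a step, and put
$$D=p^{*}(K_{X}+\Theta)-q^{*}(K_{X^{+}}+\Theta^{+}).$$
Then $-D$ is nef over $Z$. By the negativity lemma, $D\geq0$, and every fiber of $W\to Z$ is either contained in $\Supp D$ or disjoint from it. The divisor $D$ vanishes over $Z\setminus\Sigma$, and it is negative on some curve over each point of $\Sigma$. Hence
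\begin{equation}\tag{$*$}\label{eq--support}
\text{$D\geq0$, and $\Supp D$ is the inverse image of $\Sigma$}
\end{equation}
(cf.~\cite[Lemmas 3.38 and 3.39]{km98}). In particular, the lc centers of $(X^{+},\Theta^{+})$ are the strict transforms of the lc centers of $(X,\Theta)$ that do not map into $\Sigma$. So $(X^{+},\Delta^{+})\to Y$ is again a dlt family. If $\Delta=0$ and $X$ is terminal, then $X^{+}$ is terminal.

\begin{prop}\label{prop--step}
Let $(X,\Delta)\to Y$ be a dlt family and $\omega\in H^{2}(F,\RR)$. Put $\xi_{t}=K_{X}+\Delta+t\omega$, and suppose that $\xi_{\mu}$ is K\"ahler on $F$ for some $\mu>0$. Let
$$\lambda=\inf\{t\geq0\mid\text{$\xi_{t}$ is K\"ahler on $F$}\}.$$
Then $\lambda<\mu$, and after shrinking $Y$ one of the following holds.
\begin{enumerate}[(a)]
\item $\lambda=0$, and $K_{X}+\Delta$ is nef on $F$.
\item $X$ has a contraction as in Theorem \ref{thm--main} (b).
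\item There are a step $X\to Z\leftarrow X^{+}$ and classes $\gamma\in H^{2}(Z_{F},\RR)$, $\omega^{+}\in H^{2}(F^{+},\RR)$ such that, with $\xi_{t}^{+}=K_{X^{+}}+\Delta^{+}+t\omega^{+}$,
\begin{equation}\tag{$**$}\label{eq--classes}
\begin{split}
\xi_{t}&=\tfrac{t}{\lambda}\phi^{*}\gamma+\bigl(1-\tfrac{t}{\lambda}\bigr)(K_{X}+\Delta),\\
\xi^{+}_{t}&=\tfrac{t}{\lambda}\phi^{+*}\gamma+\bigl(1-\tfrac{t}{\lambda}\bigr)(K_{X^{+}}+\Delta^{+}).
\end{split}
\end{equation}
The class $\xi^{+}_{t}$ is K\"ahler on $F^{+}$ for $0<\lambda-t\ll1$.
\end{enumerate}
If $\omega\in\BC(X)$, then in (c) we may take $\omega^{+}\in\BC(X^{+})$, with \eqref{eq--classes} holding on the total spaces and $X^{+}$ K\"ahler.
\end{prop}

\begin{proof}
K\"ahler cones are open, so $\lambda<\mu$. The class $\xi_{\lambda}$ is nef on $F$. Suppose that $\lambda>0$. Then $\xi_{\lambda}$ is not K\"ahler on $F$, and
$$\tfrac{\mu}{\mu-\lambda}\xi_{\lambda}=K_{X}+\Delta+\tfrac{\lambda}{\mu-\lambda}\xi_{\mu}.$$
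Theorem \ref{thm--contraction} gives $\phi\colon X\to Z$ and $\gamma$ with $\xi_{\lambda}=\phi^{*}\gamma$. By (ii) of that theorem, $\phi$ is not biholomorphic near $F$. If $\dim Z<\dim X$, then (b) holds.

Otherwise $\phi$ is bimeromorphic. The pair $(X,\Delta)$ is dlt and $-(K_{X}+\Delta)$ is $\phi$-ample. So, locally over $Z$, there is a klt pair $(X,B)$ with $K_{X}+B\sim_{\RR}\frac{1}{2}(K_{X}+\Delta)$ (\cite[Lemma 2.19]{eh}). By \cite[Theorem 1.2]{fujino-bchm}, it has a log canonical model over $Z$. These local models are unique, so they glue to $\phi^{+}\colon X^{+}\to Z$. The argument for \eqref{eq--support} applies to this diagram. Every prime divisor on $X^{+}$ is a divisor on $X$ with the same discrepancy, so it does not map into $\Sigma$. Thus $\phi^{+}$ is small.

Define $\omega^{+}$ by $\xi^{+}_{\lambda}=\phi^{+*}\gamma$. Then \eqref{eq--classes} holds. A component $P^{+}$ of $F^{+}$ is an lc center, so it is the strict transform of a component $P$ of $F$ that does not map into $\Sigma$. The Stein factorization of $P^{+}\to Z_{F}$ is the normalization of $\phi(P)$, namely $Z_{P}$. By Theorem \ref{thm--contraction} (ii) and (C1), $\xi^{+}_{t}|_{P^{+}}$ is K\"ahler for $0<\lambda-t\ll1$. The last assertion follows from Theorem \ref{thm--contraction} (iii) and (C2).
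\end{proof}

If $\omega$ is K\"ahler on $F$, then so is $\xi_{\mu}$ for $\mu\gg0$. Repeated use of Proposition \ref{prop--step} defines the {\em MMP with scaling of $\omega$}. We denote its $i$-th step by
$$X_{i}\overset{\phi_{i}}{\longrightarrow}Z_{i}\longleftarrow X_{i+1},$$
and the associated data by $F_{i}$, $\Sigma_{i}$, $\xi_{i,t}$ and $\lambda_{i}$. We have $\lambda_{0}>\lambda_{1}>\cdots$, and $\xi_{i,t}$ is nef on $F_{i}$ for $\lambda_{i}\leq t\leq\lambda_{i-1}$. The base may shrink at each step. This does not affect the fibers $F_{i}$ or their strata.

\section{Asymptotic vanishing order on compact K\"ahler pairs}\label{sec4}

For a pseudo-effective class $\xi$ on a compact K\"ahler manifold $U$, let $N(\xi)$ be the negative part of its divisorial Zariski decomposition. We use the following properties (\cite[Section 3]{boucksom}, \cite[Appendix A]{dhy}).
\begin{itemize}
\item[(N1)] $N$ is homogeneous and vanishes on nef classes. Each of its coefficients is lower semicontinuous on the pseudo-effective cone.
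\item[(N2)] If $0\leq G\leq N(\xi)$, then $N(\xi-G)=N(\xi)-G$.
\item[(N3)] If $q\colon U\to V$ is bimeromorphic with $V$ normal, $\eta\in\BC(V)$ is pseudo-effective, and $R\geq0$ is $q$-exceptional, then $N(q^{*}\eta+R)=N(q^{*}\eta)+R$.
\end{itemize}
Let $\xi$ be a pseudo-effective class on a normal compact K\"ahler variety $P$, and let $E$ be a prime divisor over $P$. We define $\sigma_{E}(\xi)$ as the coefficient of $E$ in $N(\nu^{*}\xi)$, where $\nu$ is any K\"ahler resolution on which $E$ appears.

The next result rests on the construction of one minimal model for an interval of classes. This idea comes from \cite[Theorem 4.1]{birkar}; it was used in the K\"ahler setting in \cite[Lemma 4.1]{hl}. We need a form that applies to strata, which need not be $\QQ$-factorial.

\begin{prop}\label{prop--affine}
Let $(P,B)$ be a compact K\"ahler dlt pair with rational boundary, and let $\kappa$ be a K\"ahler class. Put $\zeta_{t}=K_{P}+B+t\kappa$. Suppose that $\zeta_{\tau}$ is pseudo-effective for some $\tau\geq0$. Then there is $\epsilon>0$ such that, for every prime divisor $E$ over $P$, the function $t\mapsto\sigma_{E}(\zeta_{t})$ is affine on $[\tau,\tau+\epsilon]$.
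\end{prop}

\begin{proof}
We argue in three steps.

\begin{step2}
We find an admissible resolution $\nu\colon U\to P$, a morphism $g\colon U\to T$ to a compact space, and a K\"ahler class $\gamma$ on $T$ such that
$$\nu^{*}\zeta_{\tau}=g^{*}\gamma+G,\qquad G=N(\nu^{*}\zeta_{\tau}).$$

For a suitable exceptional divisor $R_{0}\geq0$, the class $\nu_{0}^{*}\zeta_{\tau}+R_{0}$ has a good minimal model. If $\tau>0$, this follows from Lemma \ref{lem--perturb} and Theorem \ref{thm--compact} (2). If $\tau=0$, take for $R_{0}$ the negative part of the crepant boundary on $U_{0}$, and use Theorem \ref{thm--compact} (3). Let $U$ be an admissible resolution dominating this model. The pullback of $\nu_{0}^{*}\zeta_{\tau}+R_{0}$ to $U$ is the sum of a class $g^{*}\gamma$ and an effective divisor that is exceptional over the model. Apply (N3) over the model and over $P$ to obtain the claim.
\end{step2}

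\begin{step2}
We construct a model over $T$.

The volumes of curves in $T$ have a positive lower bound. So we can choose $M>0$ with $M\gamma\cdot C>2\dim P$ for every curve $C\subset T$. By (N1), we can choose $\epsilon>0$ such that
$$G'=(M+1)N(\nu^{*}\zeta_{\tau+\epsilon})-MG$$
is effective and $\Supp G'\supset\Supp G$. By Lemma \ref{lem--perturb}, write
$$\nu^{*}\zeta_{\tau+(M+1)\epsilon}+R=K_{U}+B_{U}+\beta.$$
Put
$$\eta=K_{U}+B_{U}+\beta+Mg^{*}\gamma=(M+1)\nu^{*}\zeta_{\tau+\epsilon}+R-MG.$$
By (N2) and (N3), $\eta$ is pseudo-effective and $N(\eta)=G'+R$. Theorem \ref{thm--compact} (2) gives an $\eta$-MMP $U\dashrightarrow V$ such that the induced class $\eta_{V}$ is nef.

We claim that this MMP is over $T$. Suppose that an intermediate model has a morphism $g'$ to $T$. Then the class $Mg^{*}\gamma$ descends to this model, and removing it leaves a gklt pair. The next extremal ray is negative for that pair as well. By the length bound in Theorem \ref{thm--compact} (2), the ray is spanned by a curve $C$ with $Mg'^{*}\gamma\cdot C<2\dim P$. The choice of $M$ forces $g'^{*}\gamma\cdot C=0$. Thus $g'$ contracts all curves in the ray, and it factors through the extremal contraction. By induction we obtain a morphism $g_{V}\colon V\to T$.
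\end{step2}

\begin{step2}
We compute the negative parts.

Let $p\colon W\to U$ and $q\colon W\to V$ be a common K\"ahler resolution on which a given divisor $E$ appears. Write $p^{*}\eta=q^{*}\eta_{V}+G''$, with $G''\geq0$ exceptional over $V$. By (N3), $G''=N(p^{*}\eta)$, so $p_{*}G''=G'+R$. Hence $U\dashrightarrow V$ contracts all components of $G$ and $R$. Therefore $p^{*}G$ and $p^{*}R$ are $q$-exceptional.

For $0\leq\theta\leq1$, we have
\begin{equation*}
\begin{split}
p^{*}\nu^{*}\zeta_{\tau+\theta\epsilon}+\tfrac{\theta}{M+1}p^{*}R
={}&q^{*}\bigl((1-\theta)g_{V}^{*}\gamma+\tfrac{\theta}{M+1}\eta_{V}\bigr)\\
&+(1-\theta)p^{*}G+\tfrac{\theta}{M+1}(G''+Mp^{*}G).
\end{split}
\end{equation*}
The first term on the right is the pullback of a nef class on $V$, and the rest is effective and $q$-exceptional. Apply (N3) to both sides:
$$N(p^{*}\nu^{*}\zeta_{\tau+\theta\epsilon})=(1-\theta)p^{*}G+\tfrac{\theta}{M+1}(G''+Mp^{*}G-p^{*}R).$$
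\end{step2}
This is affine in $\theta$, and $\epsilon$ was chosen independently of $E$.
\end{proof}

\section{Termination and abundance}\label{sec5}

\subsection{Special termination}

\begin{thm}\label{thm--termination}
Let $(X,\Delta)\to Y$ be a dlt family, and let $\omega$ be K\"ahler on $F$. Then the MMP with scaling of $\omega$ has finitely many steps.
\end{thm}

\begin{proof}
Suppose that it is infinite. We discard finitely many steps and renumber whenever convenient. By \eqref{eq--support}, the number of strata does not increase, and it drops whenever a stratum maps into $\Sigma_{i}$. So we may assume that no stratum maps into $\Sigma_{i}$ for any $i$.

We prove, by induction on $e$, that the strata of dimension at most $e$ are disjoint from $\phi_{i}^{-1}(\Sigma_{i})$ for $i\gg0$. For $e=\dim F$, this says that $\phi_{i}$ is biholomorphic near $F_{i}$, which is a contradiction. The case $e=0$ already holds.

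Assume the claim in dimensions less than $e$, for all $i\geq0$. Fix a stratum $P_{0}$ of dimension $e$. Let $P_{i}$ be its strict transforms, and let $(P_{i},B_{i})$ be the dlt pairs of (D2). The divisor $\lfloor B_{i}\rfloor$ is a union of smaller strata. Hence it is disjoint from $\phi_{i}^{-1}(\Sigma_{i})$, and $P_{0}\dashrightarrow P_{i}$ identifies neighborhoods of $\lfloor B_{0}\rfloor$ and $\lfloor B_{i}\rfloor$.

For a prime divisor $E$ over $P_{0}$, put
$$\delta_{i}(E)=a(E,P_{i+1},B_{i+1})-a(E,P_{i},B_{i}).$$
Restrict \eqref{eq--support} to the strict transform of $P_{i}$. We see that $\delta_{i}(E)\geq0$, and that $\delta_{i}(E)>0$ exactly when the center of $E$ on $P_{i}$ lies in $\phi_{i}^{-1}(\Sigma_{i})$. It is therefore enough to show that $\delta_{i}$ vanishes identically for $i\gg0$.

\begin{step3}\label{step--difficulty}
We show that, for $i\gg0$, we have $\delta_{i}(E)=0$ for all prime divisors $E$ on $P_{i+1}$. This is the difficulty argument of \cite{fujino-sp}.

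Let $E$ be a prime divisor on $P_{i+1}$ with $\delta_{i}(E)>0$. Then
$$a(E,P_{0},B_{0})\leq a(E,P_{i},B_{i})<a(E,P_{i+1},B_{i+1})\leq0.$$
The center of $E$ on $P_{0}$ is not contained in $\lfloor B_{0}\rfloor$. A compact dlt pair has only finitely many divisors of negative discrepancy with such a center, and their discrepancies exceed $-1$. Fix one of them. By (D2), $1+a(E,P_{i+1},B_{i+1})$ has the form $\frac{k}{rl}$, with $r$ fixed and $0\leq k\leq r$. Only finitely many such numbers exceed the positive number $1+a(E,P_{0},B_{0})$. As the discrepancy strictly increases each time, $E$ occurs for only finitely many $i$.
\end{step3}

\begin{step3}
We express the functions $\delta_{i}$ through asymptotic vanishing orders on $P_{0}$.

We may assume that the conclusion of Step \ref{step--difficulty} holds for all $i$. Then no prime divisor on $P_{i+1}$ maps into $\Sigma_{i}$, so each of them is also a divisor on $P_{i}$. Consequently, $\delta_{j}(E)=0$ whenever $E$ is a prime divisor on $P_{i}$ and $j<i$.

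Let $p_{j}\colon W\to P_{j}$, for $0\leq j\leq i$, be a common K\"ahler resolution. Put $D_{j}=\sum_{E\subset W}\delta_{j}(E)E$. For $j<i$ these divisors are effective and $p_{i}$-exceptional. By \eqref{eq--classes},
$$p_{0}^{*}(\xi_{0,t}|_{P_{0}})=p_{i}^{*}(\xi_{i,t}|_{P_{i}})+\sum_{j<i}\bigl(1-\tfrac{t}{\lambda_{j}}\bigr)D_{j}.$$
For $\lambda_{i}\leq t\leq\lambda_{i-1}$, the first term on the right is nef and the sum is effective. Put $\tau=\lim_{i\to\infty}\lambda_{i}$. By (N3), for all $E$ and all $\tau<t\leq\lambda_{0}$,
\begin{equation}\tag{$\star$}\label{eq--sigma}
\sigma_{E}(\xi_{0,t}|_{P_{0}})=\sum_{j\geq0}\max\bigl\{1-\tfrac{t}{\lambda_{j}},\,0\bigr\}\,\delta_{j}(E).
\end{equation}
Moreover, $\xi_{0,\tau}|_{P_{0}}$ is pseudo-effective, since it is a limit of pseudo-effective classes.

Choose $\mu>\lambda_{0}$ such that $\kappa=\xi_{0,\mu}|_{P_{0}}$ is K\"ahler. For $t<\mu$ we have
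$$\xi_{0,t}|_{P_{0}}=\tfrac{\mu-t}{\mu}\bigl(K_{P_{0}}+B_{0}+\tfrac{t}{\mu-t}\kappa\bigr).$$
By Proposition \ref{prop--affine} and homogeneity, the left side of \eqref{eq--sigma} is affine in $t$ on an interval $[\tau,\tau+\epsilon]$ that does not depend on $E$. The slope of the right side jumps by $\delta_{j}(E)/\lambda_{j}$ at $t=\lambda_{j}$. Hence $\delta_{j}=0$ as soon as $j\geq1$ and $\lambda_{j}<\tau+\epsilon$.
\end{step3}
This completes the induction.
\end{proof}

\subsection{Abundance}

We use the finite generation theorem \cite[Theorem 1.3]{dhp}. It states that if $\pi\colon X\to Y$ is proper, $X$ is K\"ahler, and $(X,\Delta)$ is klt with rational boundary, then the relative log canonical algebra is locally finitely generated. Passing from abundance on general fibers to relative semi-ampleness is a strategy of Nakayama \cite{nakayama}. Here nefness is assumed only on the central fiber.

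\begin{thm}\label{thm--abundance}
Let $\pi\colon(X,\Delta)\to Y$ be a dlt family with $X$ K\"ahler and $\lfloor\Delta\rfloor=0$. If $K_{X}+\Delta$ is nef on $F$, then it is semi-ample over a neighborhood of $0$.
\end{thm}

\begin{proof}
The pair $(X,\Delta)$ is klt. After shrinking $Y$, choose a multiple $L$ of $K_{X}+\Delta$ which is a line bundle and for which $\bigoplus_{j\geq0}\pi_{*}\OO_{X}(jL)$ is generated in degree one.

We first spread nefness away from $F$. Let $V$ be a connected K\"ahler manifold with a proper morphism $V\to X$ whose image meets $F$. Let $V\to S$ be a proper surjective morphism over $Y$. We claim that
\begin{equation}\tag{$\star\star$}\label{eq--nef}
\text{the pullback of $L$ is nef on a very general fiber of $V\to S$.}
\end{equation}
After a Stein factorization, $V\to S$ is a smooth family over a connected Zariski open subset of $S$. Fix K\"ahler classes $\omega_{X}$ and $\omega_{V}$. By (C2), for each $j\geq1$ the class $L+\frac{1}{j}\omega_{X}$ is K\"ahler over some neighborhood of $0$. So $L+\frac{1}{j}(\omega_{X}+\omega_{V})$, viewed on $V$, is K\"ahler over a non-empty open subset of $S$. Apply (C3) for all $j$ to obtain \eqref{eq--nef}.

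Take for $V$ a resolution of $X$, and $S=Y$. By \eqref{eq--nef} and Theorem \ref{thm--compact} (3), $L$ is semi-ample on a very general fiber. All the sheaves $\pi_{*}\OO_{X}(jL)$ commute with base change at a very general point. Hence the relative base locus of $L$ does not dominate $Y$.

Let $\nu\colon U\to X$ be a K\"ahler log resolution of the relative base ideal of $L$. Then
$$\nu^{*}L=g^{*}A+G,$$
where $g\colon U\to T$ is a contraction over $Y$, the line bundle $A$ is ample over $Y$, and the fixed part $G\geq0$ has snc support and does not dominate $Y$. By generation in degree one, the relative fixed part of $l\nu^{*}L$ is $lG$ for every $l\geq1$. So $\OO_{T}(lA)$ and $\OO_{T}(lA)\otimes g_{*}\OO_{U}(jG)$ have the same direct image on $Y$ whenever $l\geq j\geq0$. Letting $l$ be large, we obtain
$$g_{*}\OO_{U}(jG)=\OO_{T}\qquad\text{for all $j\geq0$.}$$

It remains to show that $G$ has no point over $0$. Suppose otherwise. Choose an irreducible component $Q$ of $g(\Supp G)$ with a point over $0$. Then $Q\neq T$, and \eqref{eq--nef} applies to every component of $G$ that dominates $Q$.

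We now work over a small neighborhood of a general point of $Q$. There, all components $G_{k}$ of $G$ dominate $Q$. Choose a holomorphic function $h\neq0$ on this neighborhood which vanishes on $Q$, and put
$$c=\max_{k}\frac{{\rm ord}_{G_{k}}(G)}{{\rm ord}_{G_{k}}(g^{*}h)}>0,\qquad D=c\,{\rm div}(g^{*}h)-G\geq0.$$
Let $I$ be the non-empty set of indices at which the maximum is attained. Thus $G_{k}\not\subset\Supp D$ for $k\in I$.

Let $x\in Q$ be very general, and let $\Phi$ be a component of $G_{k}\cap g^{-1}(x)$ with $k\in I$. Then $\Phi$ is a compact K\"ahler manifold that is not contained in $\Supp D$. So $D|_{\Phi}$ is effective. On the other hand, $-D|_{\Phi}\equiv G|_{\Phi}\equiv\nu^{*}L|_{\Phi}$ is nef by \eqref{eq--nef}. Therefore $D$ is disjoint from $\Phi$.

The connected fiber $g^{-1}(x)$ lies in $\Supp D\cup\bigcup_{k\in I}G_{k}$ and meets the second set. It follows that $D$ is disjoint from the whole fiber. Thus $G=c\,{\rm div}(g^{*}h)$ near $g^{-1}(x)$. For $jc\geq1$, this makes $1/h$ a germ of $g_{*}\OO_{U}(jG)=\OO_{T}$ at $x$. This contradicts $h(x)=0$.
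\end{proof}

\subsection{Proof of main results}

\begin{proof}[Proof of Theorem \ref{thm--main}]
Run the MMP with scaling of a class $\omega$ given by (K). If $X$ is K\"ahler, take for $\omega$ a K\"ahler class on $X$. By Theorem \ref{thm--termination}, case (c) of Proposition \ref{prop--step} occurs only finitely often. So $Y$ is shrunk finitely many times, and the last model falls under case (a) or (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm--good}]
Part (1) is Theorem \ref{thm--abundance} applied to $(X_{m},\Delta_{m})$.

For (2), fix a K\"ahler class $\omega$ on $X$, and run the MMP with scaling of $\omega$ around each point of $Y$. By Theorem \ref{thm--compact} (3), the sheaf $\pi_{*}\OO_{X}(k(K_{X}+\Delta))$ has positive rank for some $k>0$. Sections push forward along the MMP, so case (b) never occurs. By (1), we obtain good minimal models over the members of an open cover of $Y$. We show that any two of them, $X'$ and $X''$, agree where both are defined.

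Put $\xi_{t}=K_{X}+\Delta+t\omega$, and let $\xi'_{t}$ and $\xi''_{t}$ be the induced classes. By (C2), we may assume that $\xi'_{\mu}$ is K\"ahler on $X'$ for some $\mu>0$. The class $\xi'_{0}$ is relatively semi-ample. So $\xi'_{t}$ is positive on all curves in fibers for $0<t\leq\mu$. The same holds on $X''$.

Work locally on $Y$, and take a common resolution with projective morphisms $p$, $q'$, $q''$ to $X$, $X'$, $X''$. For small $t>0$, \eqref{eq--support} and \eqref{eq--classes} give
$$p^{*}\xi_{t}=q'^{*}\xi'_{t}+E'=q''^{*}\xi''_{t}+E'',$$
where $E'\geq0$ is $q'$-exceptional and $E''\geq0$ is $q''$-exceptional. The negativity lemma \cite[Corollary 2.16]{eh}, applied over $X'$ and over $X''$, gives $E'=E''$. Hence $q'^{*}\xi'_{t}=q''^{*}\xi''_{t}$, so $q'$ and $q''$ contract the same curves. Thus $X'\dashrightarrow X''$ is biholomorphic, and the local models glue.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor--degeneration}]
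Semistable reduction \cite{kkms} uses only finite morphisms and projective modifications, so it preserves the K\"ahler property over a smaller disc. We may therefore assume that $(X,0)\to\mathbb{D}$ is a dlt family with $X$ smooth. Apply Theorem \ref{thm--main} and Theorem \ref{thm--good} (1). The output $X'$ is terminal by \eqref{eq--support}. In case (a), a very general fiber has non-negative Kodaira dimension, so it is not uniruled. In case (b), it is covered by klt Fano varieties, so it is uniruled.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor--kulikov}]
Apply Theorem \ref{thm--main} with $\Delta=0$. The fibers over $\mathbb{D}\setminus\{0\}$ contain no $K_{X}$-negative curves. So all steps are biholomorphic over $\mathbb{D}\setminus\{0\}$, and case (b) does not occur. We obtain a terminal variety $X'$ such that $K_{X'}$ is nef on the central fiber $F'$.

For some $k>0$, the line bundle $kK_{X'}$ is trivial on uncountably many fibers. Its direct image therefore has positive rank, and it has a non-zero section. This section has no zero on a general fiber. After shrinking $\mathbb{D}$, we get $kK_{X'}\sim G$ with $G$ supported in $F'$.

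Let $c$ be the largest coefficient of $G$, and put $D=cF'-G\geq0$. Let $P$ be a component of $F'$ that is not contained in $\Supp D$; at least one exists. Then $D|_{P}$ is effective and $-D|_{P}$ is nef, so $D$ is disjoint from $P$. Since $F'$ is connected, $D=0$. Hence $kK_{X'}\sim cF'\sim0$.
\end{proof}

\end{document}
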